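\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Construction of naked singularities from smooth vacuum initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every space dimension $d\ge4$ we construct smooth, complete, asymptotically flat vacuum initial data whose maximal development has an incomplete future null infinity and a curvature singularity visible from arbitrarily far away. The singularity is modelled on an explicit five-dimensional metric, which continues the Lorentzian cone over a conformally compact Einstein metric on a disc bundle over $S^2$. On the way, we show that any sphere with positive outgoing expansion can be joined in vacuum to an asymptotically flat end.
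\end{abstract}

\section{Introduction}\label{intr}

The weak cosmic censorship conjecture goes back to Penrose \cite{Pen}. In its original form, it says that singularities which develop from regular asymptotically flat data cannot be seen from infinity. Christodoulou \cite{Chr94} found counterexamples for the Einstein-scalar field system, and the conjecture has since been stated for generic data only. Naked singularities in vacuum were constructed much later, in $3+1$ dimensions, by Rodnianski and Shlapentokh-Rothman \cite{RS,SR}. The data in these works are not smooth. In the vacuum examples the metric is only $C^{1,\alpha}$ across the past light cone of the singular point, and the curvature is already unbounded on the initial hypersurface. Naked singularities arising from smooth data are expected on numerical grounds (cf.\ the introduction of \cite{Cic26}), and they are known to exist for some matter models, such as perfect fluids \cite{GHJ}. In this paper we show that they exist in vacuum in all spacetime dimensions greater than four.

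We call a vacuum initial data set $(\Sigma^d,\bar g,K)$ asymptotically flat if the complement of a compact set is the exterior of a ball in $\mathbb R^d$, on which
\begin{align}\label{af}
\partial^j(\bar g-\delta)=O(|x|^{2-d-j}),\qquad \partial^jK=O(|x|^{1-d-j}),\qquad j\ge0.
\end{align}
For $\omega\in S^{d-1}$ and large $\rho$, let $c_{\rho,\omega}$ be the inextendible null geodesic of the maximal future development which starts at $x=\rho\omega$ with velocity $\mathbf n-\nu$. Here $\mathbf n$ is the future unit normal of $\Sigma$, and $\nu$ is the outer unit normal of the sphere $\{|x|=\rho\}$. In Christodoulou's formulation \cite{Chr99}, completeness of future null infinity requires that, for a large compact set $\Sigma_0\subset\Sigma$, the affine length of $c_{\rho,\omega}\cap J^+(\Sigma_0)$ tend to infinity with $\rho$.

\begin{theorem}\label{main}
For every $d\ge4$ there exist a smooth, complete, simply connected, asymptotically flat vacuum initial data set $(\Sigma^d,\bar g,K)$ with one end, and a nonempty open set $\mathcal O\subset S^{d-1}$, such that the following hold for $\omega\in\mathcal O$ and all large $\rho$.
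\begin{enumerate}
\item The geodesic $c_{\rho,\omega}$ is future incomplete. For every compact $\Sigma_0\subset\Sigma$, the affine length of $c_{\rho,\omega}\cap J^+(\Sigma_0)$ is bounded independently of $\rho$. In particular, future null infinity is incomplete.
\item The past of $c_{\rho,\omega}$ contains a timelike geodesic of finite length along which
$R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}=C\tau^{-4}$,
where $C>0$ and $\tau$ is the remaining proper time.
\end{enumerate}
\end{theorem}

\begin{remark}
The geodesic $c_{\rho,\omega}$ never leaves the region $|x|\ge\rho/3$ of an almost Minkowskian chart. It ends because it meets the future light cone of the singularity. When $d=4$, the singularity is an isolated point, and $\Sigma$ is $\mathbb CP^2\#\overline{\mathbb CP}{}^2$ with a point removed.
\end{remark}

\begin{remark}
Theorem \ref{main} shows that for $d\ge4$ the word ``generic'' cannot be dropped from the conjecture, even for $C^\infty$ data. We make no claim about stability. The case $d=3$ is not covered, and our $\Sigma$ is not $\mathbb R^d$.
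\end{remark}

\begin{remark}
There is numerical evidence for naked singularities in $4+1$ dimensions, from critical collapse \cite{BCS} and from unstable black strings and rings \cite{LP,FKT}. The closest earlier construction is due to An and Zhang \cite{AZ}. Their examples are $(5+1)$-dimensional, have topology $\mathbb R^{3+1}\times S^2$, are only asymptotically locally flat, and rely partly on numerical integration. They also point out that the lifts of Christodoulou's solutions to $4+1$ dimensions have unbounded curvature on the initial hypersurface.
\end{remark}

The singularity comes from Riemannian geometry. If $g_+$ is a conformally compact Einstein metric, then $-d\tau^2+\tau^2g_+$ is Ricci-flat; it is the ambient metric of Fefferman and Graham \cite{FG}. Hyperbolic space gives the inside of a light cone in Minkowski space, whereas a metric with nonzero Weyl tensor gives a singular vertex. Anderson \cite{And} suggested that five-dimensional naked singularities might be obtained by continuing such metrics across the light cone. For the Hawking--Page metrics, Cicortas \cite{Cic22} obtained extensions which end in null singularities, in spacelike singularities, or in Cauchy horizons of Taub--NUT type. What is needed is a metric $g_+$ whose cone continues smoothly and then stays regular up to the future light cone of the vertex.

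We find one by the method of Chen \cite{Che}. On circle bundles over K\"ahler-Einstein manifolds, a moment map coordinate reduces the Einstein condition to a linear first-order equation. Its solution is a rational function, and only the constant of integration prevents this function from being even. We set that constant equal to zero, and use the remaining parameter to collapse the circle smoothly. For Euler number $3$ over $S^2$ the outcome is the following.

\begin{theorem}\label{model}
Let $P$ be the principal circle bundle over the unit sphere $S^2$ with Euler number $3$, and $\vartheta$ a connection form on $P$, normalized so that $d\vartheta$ is the area form. For $0<\mu<1$, set
\begin{align*}
p=4-\mu,\qquad \xi=T/R,\qquad f=1-\mu(\xi^2-1)(2\xi^2-1),
\end{align*}
and let $\xi_*>1$ be the positive zero of $f$. Then
\begin{align}\label{g0}
g_0=-dT^2+dR^2+\frac{\mu(2\xi^2-1)}{f}(dT-\xi\,dR)^2+R^2\Big(\frac{4f}{p^2}\vartheta^2+\frac1p\,g_{S^2}\Big)
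\end{align}
is a Ricci-flat Lorentzian metric on $\{|T|<\xi_*R\}\times P$. For a suitable $\mu$, it extends smoothly to the manifold $M_0$ obtained by collapsing the fibres of $P$ over $|T|=\xi_*R>0$. The gradient of $T$ is timelike on $M_0$, and the curvature is unbounded as $R\to0$.
\end{theorem}

\begin{remark}
The underlying metric $g_+$ is not new. It is a member with zero mass parameter of the AdS-Taub-Bolt family \cite{PP,HHP}, cf.\ \cite[\S4.6.3]{Che}.
\end{remark}

The metric $g_0$ is not a small perturbation of Minkowski space, and the sections of its light cone are lens spaces. In higher dimensions we use its product with a flat torus. So a truncation of the model cannot give an asymptotically flat end, and we proceed in two steps. First we turn a section of the future light cone into a sphere by attaching thin vacuum handles, keeping the outgoing expansion positive. Then we apply the next theorem, which has no smallness or symmetry assumption.

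\begin{theorem}\label{glue}
Let $S$ be a spacelike $(d-1)$-sphere with positive outgoing expansion in a vacuum spacetime of dimension $d+1\ge5$. Then a neighborhood of $S$ embeds isometrically into a vacuum spacetime in which the outgoing null hypersurface of $S$ stays smooth until it reaches the inner boundary of an asymptotically flat spacelike end $\{|x|\ge1\}$. Up to homothety, the data on this end can be made arbitrarily close to the Euclidean data.
\end{theorem}

The mechanism behind Theorem \ref{glue} is the gravitational redshift. We send in gravitational waves which almost trap the null hypersurface. This multiplies its $j$-th transversal derivatives by $c^j$, with $c$ as small as we like. The use of shear with angle-independent strength to approach the Schwarzschild metric appears in the work of Li and Yu \cite{LY}, and the tuning of its amplitude in Raychaudhuri's equation in that of Kehle and Unger \cite{KU}.

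The paper is arranged as follows. In \S\ref{pre} we fix conventions. In \S\ref{ext} we attach handles to vacuum data and prove Theorem \ref{glue}. In \S\ref{constr} we prove Theorem \ref{model} and construct $\Sigma$. In \S\ref{inf} we study the far region and prove Theorem \ref{main}.

\section{Preliminaries}\label{pre}

Throughout, $d\ge4$ and $n=d-1$. All metrics are smooth, and all spacetimes are time-oriented. We fix a cutoff function $\psi$ on $\mathbb R$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

A pair $U=(\bar g,K)$ is called vacuum if
\begin{align*}
\Phi(U):=\big(\mathrm{Scal}(\bar g)-|K|^2+(\tr K)^2,\ \dv K-d\tr K\big)=0.
\end{align*}
The outgoing expansion of the boundary $S$ of a domain is $\theta=H_S+\tr_SK$, where $H_S$ is the mean curvature for the outer normal.

By \cite{CG}, a vacuum pair on $\Sigma$ has a maximal future development, into which every future development embeds. In it, $J^-(e)\cap J^+(\Sigma)$ is compact for each point $e$. Two vacuum spacetimes which induce the same data on a spacelike hypersurface are isometric near it. We will glue spacetimes along isometric neighborhoods of compact sets. It is always understood that they are first shrunk to small neighborhoods of the closed sets of interest, so that the result is Hausdorff.

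Corners of spacelike hypersurfaces can be rounded. Indeed, let $(t,z)$ be coordinates with $\partial_t$ timelike, and let $t=F(z)$ be a continuous graph made of finitely many closed pieces of smooth spacelike graphs. Near any point, the covectors $dt-dF$ stay in a compact subset of one convex open cone of timelike covectors. Hence mollification of $F$ gives a smooth spacelike graph.

Near a null hypersurface $\{u=0\}$ with compact sections $S$ we use Gaussian null coordinates \cite{MI}, in which
\begin{align}\label{gn}
g=-2\,du\,dv+A\,dv^2+2B_a\,dx^adv+\gamma_{ab}\,dx^adx^b,\qquad A=B=0\ \mbox{ on }\{u=0\}.
\end{align}
Thus $g^{uv}=-1$, $g^{vv}=g^{va}=0$, $g^{ua}=B^a$ and $g^{uu}=|B|^2-A$. We write $\gamma^{(j)}=\partial_u^j\gamma|_{u=0}$, and likewise for $A$ and $B$. Set
\begin{align*}
\chi=\tfrac12\partial_v\gamma^{(0)},\qquad\theta=\tr\chi,\qquad\kappa=\tfrac12A^{(1)},\qquad\zeta=\tfrac12B^{(1)}.
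\end{align*}
On $\{u=0\}$, the equations $R_{vv}=0$ and $R_{va}=0$ read
\begin{align}
\label{ray}\partial_v\theta+|\chi|^2&=\kappa\theta,\\
\label{tor}\partial_v\zeta+\theta\zeta&=d(\kappa+\theta)-\dv\chi,
\end{align}
where $d$ and $\dv$ are taken on $S$. Wherever $\theta>0$, Raychaudhuri's equation \eqref{ray} can simply be solved for $\kappa$.

\section{Extensions of vacuum data}\label{ext}

\subsection{The constraint equations}

On $\mathbb R^d$ we identify $U$ with $(h,K)$, where $h=\bar g-\delta$. Let $C^{k,1/2}_s$ be the weighted H\"older space of functions whose $j$-th derivatives are $O(|x|^{s-j})$. We denote by $\|U\|_k$ the norm of $C^{k+2,1/2}_{2-d}\times C^{k+1,1/2}_{1-d}$, and by $|\cdot|_k$ the norm of $C^{k,1/2}_{2-2d}$. The next lemma uses the conic kernels of Mao and Tao \cite{MT}.

\begin{lemma}\label{con}
Given $k$, let $U_0,e_0\in C_c^\infty(\mathbb R^d)$ have sufficiently small norms $\|U_0\|_k$ and $|e_0|_k$. Then there is a $V$ such that
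\begin{align*}
\Phi(U_0+V)=\Phi(U_0)-e_0,\qquad\|V\|_k\le C|e_0|_k,\qquad\|V\|_j<\infty\ \mbox{ for all }j.
\end{align*}
Moreover, either of the following can be arranged.
\begin{itemize}
\item[(a)] $\supp V\subset\supp e_0+\Lambda$, where $\Lambda$ is the closed cone of half-angle $\pi/4$ about the positive $x^d$-axis.
\item[(b)] If $e_0$ is supported in $\{|x|\ge\rho\}$ with $\rho\ge1$, then so is $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Phi=\mathcal L+\mathcal N$, where $\mathcal L(h,K)=(\partial_i\partial_j\tilde h^{ij},\partial_i\tilde K^{ij})$ and $\tilde h=h-(\tr h)\delta$. The map $h\mapsto\tilde h$ is invertible. Near $0$, the map $\mathcal N$ is smooth from $\|\cdot\|_k$ to $|\cdot|_k$ and vanishes to second order.

Let $\varpi$ be a smooth function on $S^{d-1}$ with integral $1$ and support in $\Lambda$. Put
\begin{align*}
G^i=\varpi(x/|x|)\,x^i|x|^{-d},\qquad G^{ij}=G^ix^j.
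\end{align*}
Integration along rays gives $\partial_iG^i=\delta_0$ and $\partial_iG^{ij}=G^j$. Therefore
\begin{align*}
\partial_i\partial_jG^{ij}=\delta_0,\qquad\partial_i\big(G^i\delta^j_l+G^j\delta^i_l-\partial_lG^{ij}\big)=\delta^j_l\delta_0.
\end{align*}
Convolution with these two kernels defines a right inverse $\mathcal S$ of $\mathcal L$. The kernels are smooth away from $0$ and homogeneous of degrees $2-d$ and $1-d$. As $2d-2>d$, the standard potential estimates give $\|\mathcal Se\|_k\le C|e|_k$.

For (b), choose finitely many smooth functions $\psi_l$, each supported in a rotated copy $\Lambda_l$ of $\Lambda$, which on $\{|x|\ge1\}$ are homogeneous of degree zero and sum to $1$. Replace $\mathcal Se$ by $\sum_l\mathcal S_l(\psi_le)$, where $\mathcal S_l$ is the rotated operator. Since $|x+x'|\ge|x|$ for $x,x'\in\Lambda_l$, support in $\{|x|\ge\rho\}$ is preserved.

In both cases the map
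\begin{align}\label{fix}
e\longmapsto-e_0-\mathcal N(U_0+\mathcal Se)+\mathcal N(U_0)
\end{align}
is a contraction of a small ball, and it preserves the support condition. We take $V=\mathcal Se$, where $e$ is the fixed point.

It remains to prove the higher regularity. Let $\mathsf a$ be an affine map close to the identity. Then $e\circ\mathsf a$ is the small fixed point of the map obtained from \eqref{fix} by this change of variables. The transformed functions $U_0,e_0,\psi_l$, kernels and derivatives depend smoothly on $\mathsf a$. By the implicit function theorem, $\mathsf a\mapsto e\circ\mathsf a$ is smooth with values in $C^{k,1/2}_{2-2d}$. So $e$ stays in this space under repeated application of $\partial_i$ and $x^j\partial_i$, i.e., $|e|_j<\infty$ for all $j$.
\end{proof}

\subsection{Handles}

\begin{proposition}\label{handle}
Let $W^d$ be a compact domain in a vacuum initial data set, with $\theta>0$ on $\partial W$. Let $W'$ be obtained from $W$ by attaching a handle of index $j$, $1\le j\le d-2$. Then the data near $W$ extend to vacuum data near a copy of $W'$ containing $W$, such that $\theta>0$ on $\partial W'$. Outside an arbitrarily small neighborhood of the attaching sphere, $\partial W$ remains part of $\partial W'$.
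\end{proposition}

\begin{proof}
Let $D$ be the core disc, inside an open manifold containing $W$ and the handle. Extend the data from a neighborhood of $W$ to an arbitrary smooth pair $U$. We may assume that near $\partial W$ the disc $D$ consists of geodesics normal to $\partial W$.

We first make $U$ vacuum near $D$. Let $\{y=0\}$ be a hypersurface containing $D$, with unit normal $\nu$. Suppose $\Phi(U)=O(y^i)$, $i\ge0$. Adding $(y^{i+2}a,y^{i+1}b)$ to $U$ changes the two components of $\Phi(U)$, modulo $O(y^{i+1})$, by positive multiples of
\begin{align*}
y^i\big(a(\nu,\nu)-\tr a\big),\qquad y^i\big(b(\nu,\cdot)-(\tr b)\nu^\flat\big).
\end{align*}
These expressions are pointwise surjective in $(a,b)$. By induction and Borel's lemma, we may assume that $\Phi(U)$ vanishes to infinite order on $\{y=0\}$ near $D$, with $U$ unchanged near $W$.

Choose finitely many cutoff functions $\psi_l$, supported away from $W$, whose sum is $1$ near $D\cap\supp\Phi(U)$. We take each support in a chart where $x^d$ is a multiple of $y$ and where, after rescaling, $U$ is the restriction of a compactly supported pair as small as Lemma \ref{con} requires. The terms $e_l=\psi_l\,\psi(y/\lambda)\,\Phi(U)$ tend to zero in $C^\infty$ as $\lambda\to0$. Remove them one after another by Lemma \ref{con}(a), multiplying each correction by $\psi(y/\eta)$. For a small fixed $\eta$ and $\lambda<\eta$, the truncated corrections are supported in their charts and away from $W$. They tend to zero with $\lambda$, so the smallness condition persists at each step. On $\{|y|<\eta\}$ the new value of $\Phi$ is $\Phi(U)-\sum_le_l$. The new pair is therefore vacuum near $W\cup D$.

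Next we construct $\partial W'$ in this neighborhood, adapting the mean convex surgery of Lawson and Michelsohn \cite{LM}. Let $z$ be the signed distance from $\partial W$, positive outside. Let $\rho$ be the distance from $D$, slightly prolonged into $W$. For small $\rho$ and $z$,
\begin{align*}
\Delta\rho=\frac{d-j-1}{\rho}+O(1),\qquad\langle\nabla\rho,\nabla z\rangle=O(\rho),\qquad\Hess\rho(\nabla z,\nabla z)=O(1),
\end{align*}
where $\Delta=\tr\Hess$; also $\Hess\rho(\nabla\rho,\cdot)=0$. Consider the hypersurface on which $(\rho,z)$ lies on a plane curve with $\rho'=-\cos\varphi$ and $z'=\sin\varphi$, where $0\le\varphi\le\pi/2$ and $\varphi'\ge0$. The planar signed distance to this curve gives a defining function $G$, and along the hypersurface
\begin{align*}
dG&=\sin\varphi\,d\rho+\cos\varphi\,dz,\\
\Hess G&=\sin\varphi\Hess\rho+\cos\varphi\Hess z-\varphi'(\sin\varphi\,dz-\cos\varphi\,d\rho)^2.
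\end{align*}
Here $|dG|=1+O(\rho\sin\varphi)$, and the unit normal is $\nabla z+O(\sin\varphi)$. Let $\theta_0>0$ be a lower bound for the expansion of the level sets of $z$ near $\partial W$. As $d-j-1\ge1$, we obtain for small $\rho$ and $z$
\begin{align*}
\theta\ \ge\ \theta_0+\Big(\frac1\rho-C\Big)\sin\varphi-2\varphi'\ \ge\ \theta_0+\frac{\sin\varphi}{2\rho}-2\varphi'.
\end{align*}

Start at $(\rho_1,0)$ with $\varphi=0$, and use the term $\theta_0$ to bend to a small positive angle. Then follow $\varphi'=\sin\varphi/(4\rho)$, i.e., $\sin\varphi=(\rho_*/\rho)^{1/4}$ for some $0<\rho_*<\rho_1$. The angle $\pi/2$ is reached at $\rho=\rho_*$, and the height gained is at most
\begin{align*}
\int_{\rho_*}^{\rho_1}\big((\rho/\rho_*)^{1/2}-1\big)^{-1/2}d\rho\le C\rho_1.
\end{align*}
From there on we use the tube $\{\rho=\rho_*\}$, on which $\theta\ge\rho_*^{-1}-C$. The transitions are smoothed by lowering $\varphi'$ on short intervals. For small $\rho_1$ this is the required boundary.
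\end{proof}

\subsection{Null hypersurfaces}

A formal solution is a Taylor series in $u$ of the form \eqref{gn} whose Ricci tensor vanishes to infinite order on $\{u=0\}$. We call $(\gamma^{(0)},\kappa)$ its free data, and the values of $(\zeta,\gamma^{(1)},\gamma^{(2)},\dots)$ at some $v=v_0$ its corner data. The following lemma is well known in various gauges (cf.\ \cite{Ren,CC}).

\begin{lemma}\label{formal}
A formal solution is determined by its free data and corner data. Each Taylor coefficient depends on finitely many of these, continuously in the $C^\infty$ topology and smoothly on parameters. If free data satisfying \eqref{ray} are given on an interval, then a formal solution with these data near $v_0$ extends to the whole interval.
\end{lemma}

\begin{proof}
Equation \eqref{tor} determines $\zeta$. Omitting terms in which no factor carries two $u$-derivatives, we have
\begin{align*}
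R_{ab}&=\partial_v\partial_u\gamma_{ab}-\tfrac12g^{uu}\partial_u^2\gamma_{ab}+\cdots,\\
R_{ua}&=-\tfrac12\partial_u^2B_a+\tfrac12B^b\partial_u^2\gamma_{ab}+\cdots,\\
R_{uv}&=-\tfrac12\partial_u^2A+\tfrac12B^a\partial_u^2B_a+\cdots,
\end{align*}
where we have also displayed the term of $R_{ab}$ containing $\partial_v\partial_u\gamma$. In $R_{ab}$, the terms containing $\partial_c\partial_u\gamma$ and those quadratic in $\partial_u\gamma$ carry a factor $g^{uu}$ or $g^{uc}$, which is $O(u)$. Suppose $\gamma$ is known to order $j$, and $A,B$ to order $j+1$. Then $\partial_u^jR_{ab}=0$ is a linear ordinary differential equation in $v$ for $\gamma^{(j+1)}$. After it is solved, $\partial_u^jR_{ua}=0$ and $\partial_u^jR_{uv}=0$ give $B^{(j+2)}$ and $A^{(j+2)}$. This proves the first two assertions.

For the last one, perform this recursion on the whole interval, and compute modulo $O(u^\infty)$. The $u$-component of the contracted Bianchi identity has the form
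\begin{align*}
\partial_vR_{uu}=O(1)R_{uu}+O(u)\partial_uR_{uu}+O(u)\partial_aR_{uu}.
\end{align*}
Since $R_{uu}$ vanishes at $v_0$, its Taylor coefficients vanish for all $v$, by induction. The other components then give $\partial_u(\sqrt{\det\gamma}\,R_{va})=0$ and next $\partial_u(\sqrt{\det\gamma}\,R_{vv})=0$. By \eqref{tor} and \eqref{ray}, $R_{va}$ and $R_{vv}$ vanish as well.
\end{proof}

We need actual solutions on both sides of the null hypersurface, which contain a full neighborhood of the initial section. We get them by Rendall's method \cite{Ren} (cf.\ also \cite{Luk}), starting slightly in the past.

\begin{lemma}\label{real}
Let $S=\{u=v=0\}$ be compact with $\theta>0$ in a vacuum spacetime $(M,g)$, with $v$ an affine parameter near $S$. Suppose a formal solution is given for $v$ in a neighborhood of $[0,L]$, which agrees with $g$ near $v=0$. Then there are metrics $g_\epsilon$ on a fixed neighborhood of $\{u=0,\ 0\le v\le L\}$, and graphs $H_\epsilon=\{u=u_\epsilon(v,x),\ 0\le v\le L\}$, such that
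\begin{enumerate}
\item as $\epsilon\to0$, $u_\epsilon\to0$ in $C^\infty$, and $g_\epsilon$ converges in $C^\infty$ to a metric with the given Taylor series;
\item $H_\epsilon$ is null for $g_\epsilon$, and $g_\epsilon$ is vacuum in a neighborhood of $H_\epsilon$;
\item a neighborhood of $H_\epsilon\cap\{v=0\}$ is isometric to a neighborhood of $S$ in $M$, by a map which preserves the coordinates $x$ on $S$ and the future outgoing null direction.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\delta\ge0$, let $g^\delta$ be the expression of $g$ in the Gaussian null coordinates based on the surface $\{u=-\delta,\ v=0\}$, with the same vector $\partial_u$ along it. In the new coordinates, $S=\{u=\delta,\ v=0\}$. Fix a small $\eta>0$. Using a cutoff in $v$, interpolate between the tensor $\gamma^{(0)}$ of $g^\delta$ for $v\le\eta/2$ and the given one for $v\ge\eta$. In the interpolation region $\theta>0$, so \eqref{ray} defines $\kappa$ there. Lemma \ref{formal} and Borel's lemma give metrics $\hat g^\delta$ of the form \eqref{gn}, smooth in $\delta$ and equal to $g^\delta$ for $v\le\eta/4$, with $\Ric(\hat g^\delta)=O(u^\infty)$. The Taylor series of $\hat g^0$ is the given one.

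Take $\delta=\epsilon^2$ and write $\hat g=\hat g^\delta$. Let $E=\psi(u/\epsilon)\Ric(\hat g)$ for $u\ge0$, and $E=0$ for $u\le0$. Then $E$ is smooth and tends to zero in $C^\infty$. Since $\hat g^{uu}=O(u)$, the covectors $du+dv$ and $du+a|u|dv$ are timelike for a large constant $a$ and small $u\ne0$. So for a small fixed $\epsilon_0$, the compact region
\begin{align*}
\mathcal R=\{-\epsilon_0e^{av}\le u\le\epsilon_0e^{-av},\quad-\eta/2\le u+v\le L+\eta\}
\end{align*}
has spacelike faces. The tensor $E$ vanishes near its two past faces. On $\mathcal R$ we solve the quasilinear wave system
\begin{align}\label{red}
\Ric(g_\epsilon)-\tfrac12\mathcal L_Zg_\epsilon=\Ric(\hat g)-E,\qquad Z^\alpha=g_\epsilon^{\beta\gamma}\big(\Gamma(g_\epsilon)-\Gamma(\hat g)\big)^\alpha_{\beta\gamma},
\end{align}
with $g_\epsilon=\hat g$ near the past faces. If $E$ were zero, $\hat g$ would be the solution. By Cauchy stability, the solution exists on $\mathcal R$ for small $\epsilon$, and $g_\epsilon-\hat g\to0$ in $C^\infty$. The hypersurfaces $\{u=0\}$ and $\{v=\eta/4\}$ are null for $\hat g$. By finite speed of propagation, $g_\epsilon=\hat g$ wherever $u\le0$ or $v\le\eta/4$.

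In particular $|g_\epsilon^{uu}|\le C|u|$ uniformly, and $du+au\,dv$ remains timelike for $u>0$. Thus $\mathcal R'=\mathcal R\cap\{u<\epsilon e^{-a(v+\eta)}\}$ is a past set in $\mathcal R$. On $\mathcal R'\cap\{u\ge0\}$ the right-hand side of \eqref{red} vanishes, so the Bianchi identity gives a homogeneous linear wave equation for $Z$. As $Z=0$ for $u\le0$, we get $Z=0$ on $\mathcal R'$. Hence $g_\epsilon$ is vacuum on $\mathcal R'\cap\{u>0\}$.

Let $H_\epsilon$ be the outgoing null hypersurface of $\{u=\delta,\ v=0\}$. That of $\{u=v=0\}$ is $\{u=0\}$. By smooth dependence of geodesics on their initial values, $H_\epsilon$ is a graph with $u_\epsilon=O(\epsilon^2)$ in every $C^k$. Also $u_\epsilon>0$, because $ue^{av}$ increases along future causal curves in $\{u>0\}$. So $H_\epsilon$ lies in the open vacuum region. Assertion 3 holds because $g_\epsilon=g^\delta$ near $v=0$.
\end{proof}

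\subsection{Redshift}

Let $\mathring\gamma$ be the round metric on $S^n$. We now prove Theorem \ref{glue} in the following more precise form.

\begin{proposition}\label{end}
Let $S$ be as in Theorem \ref{glue}, and fix a diffeomorphism $S\cong S^n$. Given $k$ and $\epsilon>0$, the extension can be chosen so that
\begin{enumerate}
\item after a homothety, the data near $\{|x|\ge1\}$ are the restriction of a pair $U$ on $\mathbb R^d$ which satisfies \eqref{af} and $\|U\|_k<\epsilon$;
\item the generator which starts at $\omega\in S^n$ meets $\{|x|=1\}$, in the outgoing direction, within distance $\epsilon$ of $\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
The form \eqref{gn} and the one-form $\zeta$ are preserved by translations of $v$, by homotheties $(g,u,v)\mapsto(l^{-2}g,u/l,v/l)$, and by boosts $(u,v)\mapsto(u/c,cv)$. A boost multiplies $\gamma^{(j)}$ by $c^j$. We prolong the free data of the given spacetime in three stages, and follow the formal solution provided by Lemma \ref{formal}.

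\emph{Expansion.} Choose any continuation of $\gamma^{(0)}$ whose volume form has positive $v$-derivative, and which equals $v^2\mathring\gamma$ for large $v$. Define $\kappa$ by \eqref{ray}. For large $v$ we have $\kappa=0$, and \eqref{tor} says that $v^n\zeta$ is independent of $v$. After a homothety we may therefore assume that $\gamma^{(0)}=v^2\mathring\gamma$ near $v=1$, and that $\zeta(1)$ is as small as we wish in $C^\infty$.

\emph{Focusing.} The bundle of trace-free symmetric endomorphisms of $TS^n$ has rank greater than $n$, because $n\ge3$. So it has a section $\Pi$ with $|\Pi|\equiv1$. Choose $b_0\in C_c^\infty((1,2))$ with $\int(b_0')^2=1$ and with $\sup|b_0|$ as small as we wish. For $b=\lambda b_0$ and $v\ge1$, put
\begin{align*}
\gamma^{(0)}=r(v)^2\,\mathring\gamma(e^{2b(v)\Pi}\cdot,\cdot),\qquad\kappa=0.
\end{align*}
As an endomorphism, $\chi=(r'/r)\mathrm{Id}+b'\Pi$. Hence \eqref{ray} becomes
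\begin{align*}
nr''+\lambda^2(b_0')^2r=0,\qquad r(1)=r'(1)=1.
\end{align*}
If $r'>0$ on $[1,2]$, then $1\le r\le2$ there and $r'(2)\le1-\lambda^2/n$. So there is a first value $\lambda_*\le\sqrt n$ at which this positivity fails. Since $r'$ is nonincreasing, $c:=r'(2)$ is positive for $\lambda<\lambda_*$ and tends to zero as $\lambda\nearrow\lambda_*$.

Let $\Psi(s)$ be the one-form with $\Psi(0)=0$ whose $s$-derivative is the divergence of $\Pi$ for the metric $\mathring\gamma(e^{2s\Pi}\cdot,\cdot)$. Then \eqref{tor} reads $\partial_v(r^n\zeta)=-r^n\partial_v\Psi(b)$, and therefore
\begin{align*}
r(2)^n\zeta(2)=\zeta(1)+\int_1^2(r^n)'\,\Psi(b)\,dv.
\end{align*}
Thus $\zeta(2)$ is as small as we wish in $C^\infty$, uniformly in $\lambda\in[0,\lambda_*]$. We now fix all choices except $\lambda$. By Lemma \ref{formal}, each $\gamma^{(j)}(2)$ is bounded in $C^\infty$ for $\lambda\in[0,\lambda_*]$.

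\emph{Escape.} For $v\ge2$ we have $\gamma^{(0)}=(r(2)+c(v-2))^2\mathring\gamma$. Apply the boost by $c$, the homothety by $r(2)\in[1,2]$, and a translation. The free data become
\begin{align}\label{round}
\gamma^{(0)}=v^2\mathring\gamma,\qquad\kappa=0,\qquad v\ge1,
\end{align}
and the corner data at $v=1$ become $\zeta(2)$ and $c^jr(2)^{j-2}\gamma^{(j)}(2)$, $j\ge1$. Taking $\lambda$ close to $\lambda_*$, we can make any finite number of them as small as we wish.

The formal solution with free data \eqref{round} and zero corner data is that of the Schwarzschild metric
\begin{align*}
-(1-r^{2-d})\,dw^2-2\,dw\,dr+r^2\mathring\gamma
\end{align*}
along $\{w=0\}$, with $v=r$. Indeed, $\zeta=0$ by symmetry, and the transversal null hypersurface through $r=1$ is the past horizon, all of whose sections are unit spheres. Near the sphere $r=L$, divide this metric by $L^2$ and the usual static coordinates $(t,x)$ by $L$. The sphere becomes $\{t=0,\ |x|=1\}$, and the metric tends to the Minkowski metric as $L\to\infty$.

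Choose first $L$ large and then the corner data small. Apply Lemma \ref{real} to the whole formal solution, and replace $u$ by $u-u_\epsilon$. We obtain a vacuum spacetime containing a null hypersurface from $S$ to a sphere $\{t=0,\ |x|=1\}$, for which assertion 2 holds. Along this sphere, the $(k+4)$-jet of the rescaled metric is arbitrarily close to that of the Minkowski metric.

Let $U_1$ be the data induced on $\{t=0\}$ near the sphere, and $U_2$ their Taylor polynomial of order $k+3$ in $|x|-1$. For small $\eta$, the pair
\begin{align*}
U_0=\psi\big(4(|x|-1)\big)U_2+\psi\big((|x|-1)/\eta\big)(U_1-U_2)
\end{align*}
is small in $C^{k+3}$ and equals $U_1$ near the sphere. Let $e_0=\Phi(U_0)$ for $|x|\ge1$, and $e_0=0$ otherwise. Then $e_0$ is smooth, small, and supported in $\{|x|\ge\rho\}$ for some $\rho>1$. By Lemma \ref{con}(b), there is a small pair $U=U_0+V$ which satisfies \eqref{af}, is vacuum near $\{|x|\ge1\}$, and equals $U_1$ near the sphere. We glue its local development to the spacetime already constructed.
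\end{proof}

\section{Constructions}\label{constr}

\subsection{Exact solutions}

Let $P$ and $\vartheta$ be as in Theorem \ref{model}. The integral of $\vartheta$ over a fibre is $4\pi/3$. For a constant $p>0$, consider
\begin{align*}
g_+=\frac{dy^2}{\alpha(y)}+\frac{4\alpha(y)}{p^2}\vartheta^2+\frac{\beta(y)}p\,g_{S^2}.
\end{align*}
By the formulas of \cite[\S4.2]{Che}, $\Ric(g_+)=-3g_+$ is equivalent to
\begin{align*}
2\beta\beta''-(\beta')^2+4=0,\qquad(\beta\alpha')'-\frac{4\alpha}\beta=6\beta,\qquad(\alpha\beta')'+\frac{4\alpha}\beta=2p+6\beta.
\end{align*}
The first equation is solved by $\beta=y^2-1$. In terms of $Q=\alpha\beta$, the other two become
\begin{align*}
Q''-\frac2\beta(yQ'-Q)=6\beta,\qquad yQ'-Q=p\beta+3\beta^2.
\end{align*}
Both hold for $Q=y^4+(p-6)y^2+p-3+Cy$. We take $C=0$ and $p=4-\mu$, so that $Q=\beta^2-\mu(y^2+1)$.

On the cone $-d\tau^2+\tau^2g_+$, introduce $T=\pm\tau y$ and $R=\tau\sqrt\beta$. Then $Q/\beta^2=f(\xi)$, and
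\begin{align*}
-d\tau^2+\frac{\tau^2dy^2}\beta=-dT^2+dR^2,\qquad\frac{\tau^2dy^2}\beta=\frac{(dT-\xi\,dR)^2}{\xi^2-1}.
\end{align*}
It follows that the cone is exactly \eqref{g0} in each of the two regions $1<\pm\xi<\xi_*$.

As a function of $\xi^2$, $f$ is a concave quadratic with $f(0)=1-\mu>0$ and $f(1)=1$. So $f>0$ for $|\xi|<\xi_*$, and $\xi_*$ is a simple zero. The $(T,R)$-block of $g_0$ has determinant $-1/f$. Thus $g_0$ is a real analytic Lorentzian metric on the connected region $|\xi|<\xi_*$, and it is Ricci-flat there by analytic continuation.

\subsection{Compactifications}

Near $\xi=\pm\xi_*$ we use $\varrho=\sqrt f$ as a radial coordinate. Then $\xi$ is a smooth function of $\varrho^2$, and
\begin{align*}
g_0=-(d(R\xi))^2+dR^2+R^2\Big(\frac{4\mu(2\xi^2-1)}{f'(\xi)^2}d\varrho^2+\frac{4\varrho^2}{p^2}\vartheta^2+\frac1p\,g_{S^2}\Big).
\end{align*}
Since $\frac32\vartheta$ has period $2\pi$, the fibres collapse smoothly if and only if $9p^2\mu(2\xi_*^2-1)=4f'(\xi_*)^2$. Using $\mu^{-1}=(\xi_*^2-1)(2\xi_*^2-1)$, we rewrite this as
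\begin{align}\label{bolt}
4\xi_*(4\xi_*^2-3)\sqrt{\xi_*^2-1}=3(8\xi_*^4-12\xi_*^2+3).
\end{align}
The range $0<\mu<1$ corresponds to $\xi_*^2>3/2$. At $\xi_*^2=3/2$, the left-hand side of \eqref{bolt} is $6\sqrt3$ and the right-hand side is $9$. For large $\xi_*$ they are asymptotic to $16\xi_*^4$ and $24\xi_*^4$. So \eqref{bolt} has a solution with $0<\mu<1$, which we fix from now on. The metric $g_+$ then lives on the interior of the disc bundle $X$ associated with $P$.

\subsection{Geometric discussion}\label{geo}

The inverse of the $(T,R)$-block of $g_0$ is $-\partial_T^2+\partial_R^2-\mu(2\xi^2-1)(\partial_T+\xi\partial_R)^2$. Hence
\begin{align}\label{grad}
|dT|^2=-(1-\mu+2\mu\xi^2),\qquad|d\xi|^2=\frac{f(\xi^2-1)}{R^2},\qquad\langle dT,d\xi\rangle=-\frac fR.
\end{align}
We orient time by $T$. The vector $\partial_T$ is timelike near $\{|\xi|\le1\}$, since $f\ge1$ for $\frac12\le\xi^2\le1$.

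\begin{proof}[Proof of Theorem \ref{model}]
Only the statement about curvature remains. In the region $\xi<-1$, the curvature tensor of the cone is $\tau^2$ times the Weyl tensor $W_+$ of $g_+$. So the Kretschmann scalar is $\tau^{-4}|W_+|^2$. The zero section of $X$ is the fixed set of the circle action, hence a totally geodesic round sphere. Its sectional curvature is not $-1$, and therefore $W_+\ne0$ along it.
\end{proof}

Let $\mathbb T$ be a flat torus of dimension $d-4$, and $M=M_0\times\mathbb T$. By a singular geodesic we mean a $\tau$-line in $\{\xi=-\xi_*\}$, over a fixed point of the zero section and of $\mathbb T$. It is a timelike geodesic along which $\tau$ decreases to zero and the Kretschmann scalar is $C\tau^{-4}$, $C>0$.

By \eqref{grad}, $\mathcal C=\{\xi=1\}\subset M$ is a null hypersurface. The volume form of its sections is proportional to $R^3$, so its expansion is positive.

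\begin{lemma}\label{see}
For every $e\in\mathcal C$ there is a singular geodesic $\sigma$ with the following property. Given $\eta>0$, each point of $\sigma$ with small $\tau$ is joined to $e$ by a future causal curve, which runs in $\{R<\eta,\ \xi<1\}$ until it meets $\mathcal C$ and then follows a generator.
\end{lemma}

\begin{proof}
Follow $-\partial_T$ from $e$ to a point $e'$ with $\xi$ slightly less than $-1$. Let $\sigma$ be a singular geodesic with the same $\mathbb T$-coordinate. In the cone over $X$, the point $(\tau,z)$ lies in the past of $(\tau',z')$ as soon as $\log(\tau/\tau')$ exceeds the distance from $z$ to $z'$. So some point of $\sigma$ is joined to $e'$, and hence to $e$, by a timelike curve with constant $\mathbb T$-coordinate. Now apply the dilations $(T,R)\mapsto(lT,lR)$ with $l\to0$. They are homotheties of $M_0$, and they preserve both $\sigma$ and the generator through $e$.
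\end{proof}

\subsection{Surgery}

Let $W_0=\{T=1,\ R\le1\}\cong X\times\mathbb T$. Its boundary $S$ is a section of $\mathcal C$, and so has $\theta>0$.

\begin{lemma}\label{top}
By attaching handles of indices between $2$ and $d-2$ to $W_0$, one can obtain a simply connected manifold $W$ with boundary $S^{d-1}$.
\end{lemma}

\begin{proof}
The orientable manifold $X\times\mathbb T$ has a handle decomposition with one $0$-handle and all indices at most $d-2$. The union of its $0$- and $1$-handles is a boundary connected sum of copies of $S^1\times D^{d-1}$. Replace it by the corresponding sum of copies of $D^2\times S^{d-2}$, which has the same boundary. We get a simply connected manifold $W_1$ with boundary $S$, built from one $0$-handle and handles of indices between $2$ and $d-2$. Remove the $0$-handle, turn the decomposition upside down, and attach the result to $W_0$. The indices stay in the same range. As $\pi_1(S)\to\pi_1(W_0)$ is onto, $W$ is simply connected by van Kampen's theorem.
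\end{proof}

For $d=4$ we have $W_1=X$. Then $W$ is the double of $X$ with a ball removed, and this double is $\mathbb CP^2\#\overline{\mathbb CP}{}^2$ because the Euler number is odd.

Apply Proposition \ref{handle} to the handles one at a time. We obtain vacuum data near $W$ which extend those near $W_0$, such that $S'=\partial W$ is a sphere with $\theta>0$. The attaching spheres have positive codimension, so we can arrange that $S'$ and $S$ share a nonempty open set $S_0$. Fix a diffeomorphism $S'\cong S^{d-1}$ and a nonempty open set $\mathcal O$ whose closure lies in $S_0$.

Now apply Proposition \ref{end} to $S'$, in the local development of these data, with $k=d+3$. The number $\epsilon$ will be chosen in \S\ref{inf}, depending only on $d$ and on $\mathcal O\subset S_0$. We multiply all metrics by the constant in that proposition.

\subsection{The initial hypersurface}

The preceding steps give a vacuum spacetime $\mathcal M$. It contains a neighborhood of the subset $\{\xi\le1,\ R\le1\}$ of $M$, and a neighborhood of the union $\Gamma$ of the four pieces
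\begin{align*}
\Gamma_1=\mathcal C\cap\{R\le1\},\quad\Gamma_2=W\setminus\operatorname{int}W_0,\quad\Gamma_3=H,\quad\Gamma_4=\{t=0,\ |x|\ge1\}.
\end{align*}
Here $H$ is the null hypersurface from $S'$ to $\{|x|=1\}$. The pieces $\Gamma_1,\Gamma_3$ are null, and $\Gamma_2,\Gamma_4$ are spacelike. The hypersurface $\Gamma$ runs from the singularity to spatial infinity, and we shall push it slightly into the past.

After shrinking $\mathcal M$, there is a function $\mathcal T$ with timelike gradient which equals $T$ near $\{\xi\le1,\ R\le1\}$, equals $1$ on $\Gamma_2$, and equals $t+2$ near $\Gamma_4$. To see this, first define $\mathcal T$ near these sets. Extend it to $H$ so that it increases along the generators with positive derivative, and then off $H$ with a large transversal derivative. Local extensions which agree on the hypersurface can be patched by a partition of unity.

Let $Y$ be a timelike vector field with $Y\mathcal T=1$, equal to $\partial_T$ near $\Gamma_1\cap\{\frac14\le R\le\frac34\}$. Projection along $Y$ onto a spacelike hypersurface sends a future outgoing null direction to an outward direction. Thus, at each junction, the next piece of $\Gamma$ projects to the outer side of the preceding ones. The flow of $Y$ therefore gives product coordinates $(\mathcal T,z)$ near $\Gamma\setminus\{R<\frac14\}$, in which $\Gamma$ is a continuous graph $\mathcal T=F(z)$, smooth on each piece.

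Let $0\le\psi_1\le1$ be a smooth function of $z$ which vanishes for $|x|\ge3$ and equals $1$ off $\{|x|\ge2\}$. Over the complement of $\{R<\frac12\}$, consider the graph of
\begin{align*}
F_\delta=F-\delta\psi_1e^{aF}.
\end{align*}

\begin{lemma}
For large $a$, and then small $\delta>0$, every piece of this graph is spacelike.
\end{lemma}

\begin{proof}
This is clear over $\Gamma_2$ and $\Gamma_4$, as only a compact part is moved. Over the compact null pieces, $\ell=d\mathcal T-dF$ is null on $\Gamma$, and $\langle\ell,d\mathcal T\rangle\le-c_0<0$. With $s=\delta e^{aF}$, the new conormal is $(1-as)\ell+as\,d\mathcal T$, evaluated at a point displaced by $s$. Its squared norm is at most $Cs-2c_0as+O(a^2s^2)$, where $C$ does not depend on $a$.
\end{proof}

At $R=\frac12$ this graph has $\xi=\xi_0$ for a constant $\xi_0\in(0,1)$. Continue it inwards by $\xi=\xi_0+\delta_1\log(2R)$ until $\xi=-\frac12$. By \eqref{grad} and scale invariance, the conormal $d\xi-\delta_1dR/R$ is timelike for small $\delta_1>0$. From there on, continue by the level set of $T$, a negative constant, up to the zero section $\xi=-\xi_*$. Finally, round all corners as in \S\ref{pre}.

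The result is a smooth spacelike hypersurface $\Sigma$, diffeomorphic to the interior of $W$. It agrees with $\Gamma_4$ for $|x|\ge3$, and the rest of it is compact. So the induced data are smooth, vacuum, complete and asymptotically flat. Notice that $\Sigma$ lies strictly below $\Gamma_1\cup\Gamma_2\cup\Gamma_3$, and passes below the singularity.

Let $\mathcal K$ be the set of points which lie on or above $\Sigma$ and strictly below $\Gamma$. For $R\le\frac12$, the latter condition means $\xi<1$.

\begin{lemma}\label{dep}
A past inextendible causal curve in $\mathcal M$ which starts in $\mathcal K$ meets $\Sigma$, and stays in $\mathcal K$ until then.
\end{lemma}

\begin{proof}
The hypersurface $\Gamma$ is locally a uniform limit of spacelike graphs, so it is locally achronal. Hence a past-directed causal curve cannot reach it from below. Suppose the curve stays in $\mathcal K\setminus\Sigma$ forever. It cannot remain in a compact set, since $d\mathcal T$ is timelike. For each $\eta>0$, the set $\overline{\mathcal K}\setminus\{R<\eta\}$ is compact. So $R\to0$ along a sequence of points on the curve. As $|T|\le\xi_*R$, the monotone function $\mathcal T$ decreases to zero along the curve.

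Now $\mathcal T\ge\frac14$ on $\mathcal K\setminus\{R<\frac12\}$. The curve thus eventually lies in $\{R<\frac12,\ 0<\xi<1\}$. By \eqref{grad}, $\xi$ decreases there, and so stays in some interval $[0,\xi_1]$ with $\xi_1<1$. In this range, \eqref{grad} and scale invariance give $|d\log R|\le C|d\xi|$ on causal vectors. Hence $R$ is bounded away from zero, a contradiction.
\end{proof}

\section{Null infinity}\label{inf}

\subsection{The far region}

Let $U$ be the pair on $\mathbb R^d$ given by Proposition \ref{end}. It need not be vacuum inside the unit ball, so we use a global existence result for the reduced equations alone. The argument is a simple case of the method of Lindblad and Rodnianski \cite{LR} (cf.\ \cite{CCL} for higher dimensions). Write $r=|x|$ and $q=r-t$, and let $m$ be the Minkowski metric.

\begin{lemma}\label{glob}
Let $N=d+3$. If $U$ is smooth and $\|U\|_N\le\epsilon$ is small, then the Einstein equations in wave coordinates, with data $U$, have a global smooth solution $g=m+h$. It satisfies $|h|\le C\epsilon$ and
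\begin{align}\label{dec}
|h|+|\partial h|\le C\epsilon(1+t+r)^{-3/2}\qquad\mbox{for }t\ge0,\ q\ge0.
\end{align}
It is vacuum on the domain of dependence of any open set on which $\Phi(U)=0$.
\end{lemma}

\begin{proof}
The equations have the form $g^{\alpha\beta}\partial_\alpha\partial_\beta h=\mathcal Q(h)(\partial h,\partial h)$. As usual, we take unit lapse and zero shift at $t=0$, and choose $\partial_tg_{0\alpha}$ so that the wave gauge condition holds there. The last assertion is then standard. By time reversal it is enough to treat $t\ge0$. By cutting off the data at large radii and using finite speed of propagation, it is enough to prove uniform estimates for compactly supported data.

Let $w(q)$ be smooth and nondecreasing, with $w=1$ for $q\le1$ and $w=q^{3/2}$ for $q\ge2$. Let $Z$ range over the translations, rotations, boosts and the scaling field. Put
\begin{align*}
\mathsf E(t)=\sum_{|I|\le N}\|w^{1/2}\partial Z^Ih(t)\|_{L^2},
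\end{align*}
and assume that $\mathsf E$ is small on some time interval. The Klainerman--Sobolev inequality gives, for $|I|\le(N+1)/2$,
\begin{align*}
|\partial Z^Ih|\le C\mathsf E\,(1+t+r)^{-3/2}(1+|q|)^{-1/2}w^{-1/2},
\end{align*}
where we used $d\ge4$. Integrating from $r=\infty$, we get for the same $I$
\begin{align*}
|Z^Ih|\le C\mathsf E\,(1+t+r)^{-3/2}\big(1+\max(-q,0)\big)^{1/2}.
\end{align*}
We also have the Hardy inequality
\begin{align*}
\|w^{1/2}(1+|q|)^{-1}\phi\|_{L^2}\le C\|w^{1/2}\partial_r\phi\|_{L^2}.
\end{align*}
To prove it, let $w_1(q)=\int_{-\infty}^qw(s)(1+|s|)^{-2}ds$, integrate $\partial_r(w_1r^{d-1}\phi^2)$, and use $w_1^2\le Cww_1'$.

Now commute the equations with $Z^I$, $|I|\le N$. Since $|\partial\phi|\le C(1+|q|)^{-1}\sum|Z\phi|$, we obtain
\begin{align*}
|g^{\alpha\beta}\partial_\alpha\partial_\beta Z^Ih|\le C\sum\Big(|\partial Z^Jh|+\frac{|Z^Jh|}{1+|q|}\Big)|\partial Z^{J'}h|,
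\end{align*}
where the sum is over $|J|,|J'|\le N$ with $|J|+|J'|\le N+1$. In each term, estimate the factor of lower order pointwise and the other in $L^2(w\,dx)$. The norm of the right-hand side is then at most $C(1+t)^{-3/2}\mathsf E^2$.

Multiply by $w\,\partial_tZ^Ih$ and integrate. The Minkowskian part of the term containing $w'$ has a favorable sign. The remaining errors are bounded by $C(w|\partial h|+w'|h|)|\partial Z^Ih|^2$, and $w'$ is supported in $\{q\ge1\}$. Hence
\begin{align*}
\mathsf E(t)\le C\mathsf E(0)+C\int_0^t(1+s)^{-3/2}\mathsf E(s)^2ds.
\end{align*}
Finally, $\mathsf E(0)\le C\epsilon$ because $\int_1^\infty r^{5/2-d}dr<\infty$. A continuity argument gives $\mathsf E\le C\epsilon$ for all time, and the lemma follows.
\end{proof}

In this solution, let $\mathcal B=\{t=0,\ |x|\le1\}$ and $\mathcal E=\{t\ge0\}\setminus J^+(\mathcal B)$. Thus $\mathcal E$ is the future domain of dependence of $\{t=0,\ |x|>1\}$. The constraints hold on a neighborhood of $\{|x|\ge1\}$, so $g$ is vacuum near $\overline{\mathcal E}$.

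\begin{lemma}\label{far}
For large $\rho$, the geodesic $c_{\rho,\omega}$ of $g$ leaves $\mathcal E$ at some point $e$. Up to that point, $r\ge\rho/3$ and $dq/ds\le-1$, where $s$ is the affine parameter. There is a causal curve in $\overline{\mathcal E}$ to $e$ from a point $\omega'$ of the unit sphere $\partial\mathcal B$, with $|\omega'-\omega|\le C\sqrt\epsilon+C\rho^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{dec}, a causal curve in $\{q\ge0\}$ has speed at most $1+C\epsilon(1+t)^{-3/2}$. So it satisfies
\begin{align}\label{speed}
|x(t_2)-x(t_1)|\le t_2-t_1+C\epsilon,\qquad t_1\le t_2.
\end{align}
Likewise, radial curves from $\partial\mathcal B$ with speed $1-C\epsilon(1+t)^{-3/2}$ are timelike. So are all the $t$-lines. It follows that
\begin{align}\label{incl}
\overline{\mathcal E}\subset\{q\ge1-C\epsilon\}.
\end{align}

As long as $c_{\rho,\omega}$ lies in $\{q\ge0\}$ and its velocity is close to $(1,-\omega)$, we have $s\le\rho$ and $t+r\ge\rho/2$. The Christoffel symbols are then $O(\rho^{-3/2})$. By a continuity argument, the velocity is $(1,-\omega)+O(\rho^{-1/2})$ until the geodesic reaches $q=0$. Hence $r\ge\rho/3$, $dq/ds\le-1$ and $x/r=\omega+O(\rho^{-1/2})$. By \eqref{incl}, the geodesic leaves $\mathcal E$ before $q=0$, at a point $e=(t,x)$.

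This point lies in $J^+(\mathcal B)\setminus I^+(\mathcal B)$. So a causal curve from $\mathcal B$ to $e$ lies in $\overline{\mathcal E}$ and starts at a point $\omega'$ with $|\omega'|=1$. By \eqref{speed} and \eqref{incl},
\begin{align*}
r-\omega'\cdot x/r\le|x-\omega'|\le t+C\epsilon\le r-1+C\epsilon.
\end{align*}
Therefore $|\omega'-x/r|\le C\sqrt\epsilon$.
\end{proof}

\subsection{Incompleteness}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\epsilon$ so small that Lemma \ref{glob} applies, and so that $C\sqrt\epsilon+\epsilon$ is less than the distance from $\mathcal O$ to the complement of $S_0$. Enlarge $\mathcal M$ by a neighborhood of $\overline{\mathcal E}$, and set $\mathcal D=\mathcal K\cup\mathcal E$. This is a vacuum spacetime with past boundary $\Sigma$. A past inextendible causal curve from $\mathcal E$ reaches $\{t=0,\ |x|>1\}$, where it either lies on $\Sigma$ or enters $\mathcal K$. By Lemma \ref{dep}, every past inextendible causal curve from $\mathcal D$ meets $\Sigma$, and stays in $\mathcal D$ until then. So $\mathcal D$ is a future development of $\Sigma$, and we regard it as a subset of the maximal one.

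Let $\omega\in\mathcal O$, let $\rho$ be large, and let $e$ and $\omega'$ be as in Lemma \ref{far}. Denote by $c$ the part of the geodesic before $e$. By Proposition \ref{end}, the generator of $H$ which ends at $\omega'$ starts at a point of $S_0\subset\mathcal C$. Let $\sigma$ be the singular geodesic which Lemma \ref{see} assigns to this point. Each point of $\sigma$ with small $\tau$ is joined to $e$ by a causal curve in $\mathcal M$, which goes to $\mathcal C$, runs along $\mathcal C$ and $H$ to $\omega'$, and then on to $e$. This curve does not meet $\Sigma$.

Prolong the curve slightly backwards along $\sigma$. It can then be deformed into a nearby timelike curve which ends on $c$ and still misses $\Sigma$. Followed backwards from $c\subset\mathcal D$, the new curve stays in $\mathcal D$. Hence a final segment of $\sigma$ lies in $\mathcal D$, in the past of $c$. This proves assertion 2.

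Suppose $c$ had a future endpoint $e'$ in the maximal development. Then this segment of $\sigma$ would lie in the compact set $J^-(e')\cap J^+(\Sigma)$. That is impossible, because the Kretschmann scalar is unbounded along $\sigma$. So $c$ is the whole of $c_{\rho,\omega}$, and it has finite affine length.

Finally, let $\Sigma_0\subset\Sigma$ be compact, and choose $\rho_0\ge3$ such that $\Sigma_0$ misses $\{|x|>\rho_0\}$. By \eqref{speed}, a point of $\mathcal E$ with $q>\rho_0+C\epsilon$ is not in $J^+(\Sigma_0)$. Along $c$ we have $q\ge1-C\epsilon$ and $dq/ds\le-1$. The affine length of $c\cap J^+(\Sigma_0)$ is therefore at most $\rho_0$. This proves assertion 1.
\end{proof}

\end{document}
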